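\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BV}{\operatorname{BV}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Linear extension of Sobolev and BV functions from arbitrary subsets of metric spaces
under a Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a complete doubling metric measure space supporting a $p$-Poincar\'e inequality.
For $1<p<\infty$ we show that the traces of Sobolev functions on an \emph{arbitrary} set
$E\subset X$ admit a bounded linear extension operator, with a norm bound independent of $E$.
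For $p=1$ we prove the same for BV functions and arbitrary measurable sets. We also show that
every $N^{1,1}$-extension domain has a linear extension operator, which answers a question of
Haj\l asz, Koskela and Tuominen.
\end{abstract}

\section{Introduction}

Let $1\le p<\infty$ and $E\subset\R^n$. A function in $W^{1,p}(\R^n)$ is well defined outside a
set of $p$-capacity zero, and so it can be restricted to $E$. The restrictions form the trace
space $W^{1,p}(\R^n)|_E$, in which the norm of $f$ is the infimum of the norms of its
extensions. Every $f$ therefore has an almost optimal extension. A basic problem, rooted in the
work of Whitney~\cite{Wh}, asks whether this extension can be chosen to depend \emph{linearly}
on $f$.

For $p=2$ an orthogonal projection does this. For $p>n$ the problem was solved for all sets by
Shvartsman~\cite{Sh1}, and for derivatives of every order by Fefferman, Israel and
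Luli~\cite{FIL}. For $1<p\le n$ the known operators average $f$ over pieces of $E$, and they
require $E$ to be large at every location and scale. They cover Ahlfors regular
sets~\cite{JW,Sh2,HKT} and, more generally, sets with a uniform lower bound on a Hausdorff
content of dimension greater than $n-p$~\cite{Ry,VT}; see~\cite{Ty1} for metric spaces. For
general compact sets Tyulenev~\cite{Ty2} obtained linear operators with an arbitrarily small
loss in the exponent.

For $p=1$ the answer is negative already when $E$ is a hyperplane, by a theorem of
Peetre~\cite{Pe}. The natural problem then concerns domains. Haj\l asz, Koskela and
Tuominen~\cite{HKT} proved for $p>1$ that if each function in $W^{1,p}(\Omega)$ extends to
$\R^n$, then there is a bounded linear extension operator, and they asked whether this holds for
$p=1$. It is known for bounded simply connected planar domains~\cite{KRZ}. The same problem
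arises for BV functions, which are classically extended one level set at a time~\cite{BM}.
See~\cite{GR1,GR2} for recent work on extension sets for $p=1$.

This paper solves these problems in every complete doubling metric measure space $X$ that
supports a $p$-Poincar\'e inequality. If $1<p<\infty$, then for \emph{every} set $E\subset X$
there is a linear extension operator
\[
N^{1,p}(X)|_E\to N^{1,p}(X)
\]
whose norm is bounded independently of $E$, see Theorem~\ref{thm:p}. If $p=1$, then for
\emph{every} measurable set $E$ there is such an operator $\BV(X)|_E\to\BV(X)$, see
Theorem~\ref{thm:BV}. Finally, the question from~\cite{HKT} has a positive answer, see
Theorem~\ref{thm:one}. To our knowledge all three results are new in $\R^n$, the first one for
$1<p\le n$, $p\ne2$. The operators are obtained by compactness, and we have no explicit formula
for them.

Our starting point is the paper of Durand-Cartagena, Eriksson-Bique, Korte and
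Shanmugalingam~\cite{DEKS}. They use the Min-Max theorem to pass from one good curve for each
weight to a Semmes family of curves that is good for all weights. We use it to pass from one
good operator for each finite family of functions to an operator that is good for all
functions. This reduces the linear problem to a nonlinear one. Given $u:X\to\ell^p_N$ and a
subspace $Y_0\subset\ell^p_N$, we must push $u$ into $Y_0$, keeping the values that already lie
there and increasing the energy by a factor independent of $N$. For $p>1$ the key fact is that
the gradient of $u$ generates a metric on $X$ whose Nagata dimension is bounded independently
of $u$ (Lemma~\ref{lem:cover}). For $p=1$ it is replaced by a partition result for
vector-valued maps (Proposition~\ref{prop:partition}), which relies on the Semmes family
of~\cite{DEKS}.

Several ingredients have antecedents. Moitra~\cite{Mo} used a min-max argument to average
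retractions of finite graphs; see also~\cite{MM}. For $p>n$, Shvartsman~\cite{Sh3} represented
the Sobolev space as a union of Lipschitz spaces. The passage from covers to Lipschitz
extensions follows Lang and Schlichenmaier~\cite{LS}; see also~\cite{LN}. The decomposition in
Lemma~\ref{lem:blocks} is a blocking argument familiar from the study of subspaces
of~$\ell^1$~\cite{JZ,GKL}.

\section{Traces of Sobolev and BV functions}

Throughout, $(X,d)$ is a complete metric space with more than one point, and $\mu$ is a Borel
regular measure that is \emph{doubling}: $0<\mu(2B)\le C\mu(B)<\infty$ for all open balls $B$.
The mean of $u$ over a set $A$ is $u_A=\fint_Au\,d\mu$. Unless stated otherwise, the constants
$C,c>0$ depend only on the \emph{data}, that is, on $p$, the doubling constant and the constants
in the Poincar\'e inequality. For the standard facts in this section see~\cite{BB,HKST}.

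\subsection{The spaces $N^{1,p}(X)$ and $\BV(X)$}

\begin{defn}
A Borel function $g\ge0$ is an \emph{upper gradient} of a map $u$ from $X$ to a normed space if
$|u(x)-u(y)|\le\int_\gamma g\,ds$ for each non-constant rectifiable curve $\gamma$ with end
points $x,y$. It is a \emph{$p$-weak upper gradient} if this fails only for a curve family of
$p$-modulus zero. The space $N^{1,p}(X)$ consists of the $p$-integrable functions that have a
$p$-weak upper gradient in $L^p(X)$. The minimal such gradient is denoted $g_u$, and
$\|u\|_{N^{1,p}}^p=\int_X(|u|^p+g_u^p)\,d\mu$.
\end{defn}

A set has \emph{capacity zero} if it is $\mu$-null and the curves meeting it have $p$-modulus
zero. A property holds \emph{q.e.} if it holds outside such a set. Two functions in $N^{1,p}(X)$
that agree a.e.\ agree q.e., and they are identified. Then $N^{1,p}(X)$ is a Banach space, and
each convergent sequence in it has a subsequence that converges q.e. The same definitions apply
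to open subsets of $X$. In $\R^n$ one obtains the quasicontinuous representatives of the usual
Sobolev functions.

\begin{defn}[\cite{Mi}]
For $u\in L^1(X)$ let $\|Du\|(X)$ be the infimum of $\liminf_i\int_Xg_{u_i}\,d\mu$ over all
sequences of locally Lipschitz functions $u_i$ that converge to $u$ in $L^1_{\rm loc}(X)$. The
space $\BV(X)$ consists of those $u$ with $\|u\|_{\BV}=\|u\|_{L^1}+\|Du\|(X)<\infty$.
\end{defn}

Localizing this definition gives a Radon measure $\|Du\|$. The definitions based on curves give
the same space, see~\cite{DEKS,NPS,APS}.

\begin{defn}
For $E\subset X$, the \emph{trace space} $N^{1,p}(X)|_E$ consists of the restrictions to $E$ of
functions in $N^{1,p}(X)$, identified when they agree q.e. For measurable $E$, the space
$\BV(X)|_E$ consists of the restrictions of BV functions, identified when they agree a.e. Both
carry the quotient norm. An \emph{extension operator} is a right inverse of the restriction map.
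\end{defn}

\subsection{Poincar\'e inequalities and Semmes families of curves}

\begin{defn}
We say that $X$ supports a \emph{$p$-Poincar\'e inequality} if there are $C,\lambda\ge1$ such that
\[
\fint_B|u-u_B|\,d\mu\le Cr\Big(\fint_{\lambda B}g^p\,d\mu\Big)^{1/p}
\]
for each ball $B$ of radius $r$, each locally integrable $u$ and each upper gradient $g$ of $u$.
\end{defn}

The inequality then also holds for $p$-weak upper gradients. We enlarge $\lambda$ when needed.

Suppose that it holds with $1<p<\infty$. Then a $q$-Poincar\'e inequality holds for some
$1\le q<p$, where $q$ and the constants depend only on the data~\cite{KZ}. The space
$N^{1,p}(X)$ is reflexive~\cite{Ch}, and on it $u\mapsto\|g_u\|_{L^p}$ is lower semicontinuous
under $L^p$-convergence. Each $u\in N^{1,p}(X)$ satisfies $u_{B(x,r)}\to u(x)$ as $r\to0$ for
q.e.\ $x$, see~\cite{KL} and~\cite[Section~9.2]{HKST}.

Suppose next that it holds with $p=1$. By~\cite{HK} there is $0<\kappa<1$, depending only on the
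data, such that
\begin{equation}\label{eq:SP}
\Big(\fint_B|u-u_B|^{1/\kappa}\,d\mu\Big)^{\kappa}\le Cr\fint_{\lambda B}g\,d\mu.
\end{equation}
We have $\|u\|_{\BV}\le\|u\|_{N^{1,1}}$. Closed balls of $\BV(X)$ are compact in
$L^1_{\rm loc}(X)$, and
\begin{equation}\label{eq:BVPI}
\int_B|u-u_B|\,d\mu\le Cr\|Du\|(\lambda B)\qquad\text{for }u\in\BV(X),
\end{equation}
see~\cite{Mi}. By~\cite{DEKS} (see also~\cite{FO}), for $x\ne y$ there is a probability measure
$\sigma_{xy}$ on the rectifiable curves from $x$ to $y$ such that, for all Borel $g\ge0$,
\[
\iint_\gamma g\,ds\,d\sigma_{xy}(\gamma)\le
C\sum_{a\in\{x,y\}}\int_{B(a,Cd(x,y))}\frac{g(z)\,d(a,z)}{\mu(B(a,d(a,z)))}\,d\mu(z).
\]
If $g$ is an upper gradient of a continuous map $u$ into a Banach space, then the left-hand side
is at least $|u(x)-u(y)|$. Integration over $x,y\in B$ gives
\begin{equation}\label{eq:vectorPI}
\int_B|u-u_B|\,d\mu\le Cr\int_{\lambda B}g\,d\mu,
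\end{equation}
with constants that do not depend on the Banach space.

\subsection{Discrete convolutions}\label{sec:net}

For $\eps=2^{-n}\le1$ let $V$ be a maximal $\eps$-separated subset of $X$. For $x\in V$ put
$B_x=B(x,\eps)$ and $m_x=\mu(B_x)$. We join distinct $x,y\in V$ by an edge, and write $x\sim y$,
if $d(x,y)<3\eps$. This graph has bounded degree. Fix a partition of unity $(\varphi_x)_{x\in V}$
such that $\varphi_x$ is $C/\eps$-Lipschitz, is supported in $2B_x$, and equals $1$ on
$\frac14B_x$. For a map $v$ from $V$ to a normed space put $\bar v=\sum_xv(x)\varphi_x$. This map
is locally Lipschitz and has the upper gradient
\begin{equation}\label{eq:conv}
\frac C\eps\sum_{x\in V}\sum_{y\sim x}|v(x)-v(y)|\,\chi_{B_x}.
\end{equation}
If $u\in L^p(X)$ and $v(x)=u_{B_x}$, then $\bar v\to u$ in $L^p(X)$ as $\eps\to0$.

\subsection{Linear selections and the Min-Max theorem}

\begin{prop}[Min-Max theorem {\cite[Theorem~9.4.2]{Ru}}]\label{prop:minmax}
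Let $G$ be a convex set and $K$ a compact convex subset of a topological vector space. If
$F:G\times K\to\R$ is convex in the first variable, and concave and continuous in the second,
then $\sup_K\inf_GF=\inf_G\sup_KF$.
\end{prop}

Let $\mathcal X$ be a normed space and $\mathcal N$ a subspace. A \emph{selection} on a subspace
$\mathcal Y\subset\mathcal X$ is a linear map $T:\mathcal Y\to\mathcal X$ that vanishes on
$\mathcal Y\cap\mathcal N$ and satisfies $Tu-u\in\mathcal N$ for all $u\in\mathcal Y$. A
selection on $\mathcal X$ induces a linear right inverse, of the same norm, of the quotient map
$\mathcal X\to\mathcal X/\mathcal N$.

\begin{lem}\label{lem:select}
Assume that $\mathcal X$ has a Hausdorff vector topology in which $\mathcal N$ is closed and
closed balls are compact. Let $p,A\ge1$. Assume that for all $N$ and all
$u_1,\dots,u_N\in\mathcal X$ there is a selection $T$ on their span with
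\[
\sum_j\|Tu_j\|^p\le A^p\sum_j\|u_j\|^p.
\]
Then there is a selection on $\mathcal X$ of norm at most $2A$.
\end{lem}

\begin{proof}
Let $S=\{u_1,\dots,u_N\}\subset\mathcal X\setminus\{0\}$. Let $G$ be the convex set of selections
on the span of $S$, let $K$ be the set of probability vectors in $\R^N$, and put
\[
F(T,\alpha)=\sum_j\alpha_j\|Tu_j\|^p/\|u_j\|^p.
\]
Apply the hypothesis to the vectors $(\alpha_j+t)^{1/p}u_j/\|u_j\|$ and let $t\to0^+$. This gives
$\inf_TF(T,\alpha)\le A^p$ for each $\alpha\in K$. By Proposition~\ref{prop:minmax} there is
$T_S\in G$ with $\|T_Su\|\le2A\|u\|$ for all $u\in S$.

Take an ultrafilter on the collection of these finite sets $S$ that contains $\{S:u\in S\}$ for
each $u\ne0$. By compactness the limit $Tu=\lim_ST_Su$ exists, and $\|Tu\|\le2A\|u\|$. Linearity
and the two defining properties of a selection pass to the limit.
\end{proof}

\section{Linear extension of Sobolev functions from arbitrary sets}\label{sec:p}

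In this section $1<p<\infty$, and $X$ supports a $p$-Poincar\'e inequality, hence also a
$q$-Poincar\'e inequality with $q<p$. Fix $u_1,\dots,u_N\in N^{1,p}(X)$, not all zero, and put
$u=(u_1,\dots,u_N)$. We denote the $\ell^p$-norm on $\R^N$ by $|\cdot|$. No constant below
depends on $u$ or on $N$.

With $g_j=|u_j|+g_{u_j}$, define
\[
\omega(x,r)=\sup_{s\ge r}\bigg(\sum_{j}\Big(\fint_{B(x,s)}g_j^q\,d\mu\Big)^{p/q}\bigg)^{1/p},
\qquad I(x,r)=\int_0^r\omega(x,s)\,ds,
\]
and $w(x)=\sup_{r>0}\omega(x,r)$. The maximal theorem in $L^{p/q}(X)$, applied to each $g_j^q$,
gives
\begin{equation}\label{eq:w}
\int_Xw^p\,d\mu\le C\sum_j\|u_j\|_{N^{1,p}}^p.
\end{equation}
The function $\omega(x,\cdot)$ is positive, finite and non-increasing. Thus
$I(x,Ar)\le AI(x,r)$ for $A\ge1$. Comparing $B(x,t)$ with $B(y,2At)$ for $t\ge r$, we obtain from
the doubling property that
\begin{equation}\label{eq:harnack}
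\omega(x,r)\le C_A\,\omega(y,s)\qquad\text{if }d(x,y)\le Ar\text{ and }0<s\le Ar.
\end{equation}
Let $X_0$ be the set of points $x$ at which $I(x,1)<\infty$ and $u_{B(x,r)}\to u(x)\in\R^N$ as
$r\to0$. For $x,y\in X_0$ put
\[
\sigma(x,y)=I(x,d(x,y))+I(y,d(x,y)).
\]

\begin{lem}\label{lem:metric}
The set $X\setminus X_0$ has capacity zero. There is a metric $\delta$ on $X_0$ such that, for
$x,y\in X_0$ and each rectifiable curve $\gamma$ in $X$ joining them,
\begin{enumerate}[(a)]
\item $\delta(x,y)\le\sigma(x,y)\le C\delta(x,y)$;
\item $\delta(x,y)\le C\int_\gamma w\,ds$ and $\delta(x,y)\le d(x,y)(w(x)+w(y))$;
\item $|u(x)-u(y)|\le C\delta(x,y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma:[0,\ell]\to X$ be parametrized by arc length, with $\gamma(0)=x$.
By~\eqref{eq:harnack} we have $\omega(x,s)\le Cw(\gamma(s))$, and so
$I(x,\ell)\le C\int_\gamma w\,ds$. Also $I(x,r)\le rw(x)$. Hence, if $I(x,1)=\infty$, then
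$w(x)=\infty$ and $\int_\gamma w\,ds=\infty$ for each non-constant rectifiable curve through $x$.
As $w\in L^p(X)$, the first claim follows. These estimates also give (b) with $\sigma$ in place
of $\delta$.

Let $\delta(x,y)$ be the infimum of $\sum_i\sigma(x_i,x_{i+1})$ over all finite chains
$x=x_0,\dots,x_k=y$ in $X_0$. For such a chain put $d_i=d(x_i,x_{i+1})$ and
$s_i=d_0+\dots+d_{i-1}$. Since $d(x,x_i)\le s_i$, we have
$\omega(x,s_i+t)\le C\omega(x_i,t)$ for $t>0$. Therefore
\[
I(x,d(x,y))\le I(x,s_k)=\sum_i\int_0^{d_i}\omega(x,s_i+t)\,dt\le C\sum_iI(x_i,d_i).
\]
The same argument applies from the end point $y$. This proves (a), and hence (b).

The $q$-Poincar\'e inequality, applied to each coordinate, gives
\[
|u_{B(x,r)}-u_{B(x,r/2)}|+|u_{B(x,r)}-u_{B(y,r)}|\le Cr\,\omega(x,r)\qquad\text{if }d(x,y)\le r.
\]
Since $\sum_{k\ge0}2^{-k}r\,\omega(x,2^{-k}r)\le2I(x,r)$, a telescoping sum proves (c).
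\end{proof}

The metric $\delta$ need not be doubling. Nevertheless its Nagata dimension is bounded, because
each $\delta$-ball is well approximated in one of finitely many trees.

\begin{lem}\label{lem:cover}
For each $s>0$ there is a family $\mathcal U_s$ of subsets of $X_0$ with the following
properties. Each member has $\delta$-diameter at most $Cs$, each point lies in at most $C$
members, and each open $\delta$-ball of radius $s$ lies in some member.
\end{lem}

\begin{proof}
We use the adjacent dyadic systems of Hyt\"onen and Kairema~\cite[Section~4]{HyK}. There are
$0<\beta<1$ and $K$, depending only on the doubling constant, and partitions $\mathcal D^t_k$ of
$X$ into non-empty ``cubes'', for $1\le t\le K$ and $k\in\Z$. The partition
$\mathcal D^t_{k+1}$ refines $\mathcal D^t_k$, and the cubes of $\mathcal D^t_k$ have diameter at
most $C\beta^k$. Each ball of radius $r$ lies in a cube of some $\mathcal D^t_k$ with
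$\beta^k\le Cr$. We regard cubes of different generations $k$ as different.

For $Q\in\mathcal D^t_k$ fix $z_Q\in Q$, and let $\widehat Q\in\mathcal D^t_{k-1}$ be the parent
of $Q$. For fixed $t$ the parent relation has no cycles. So there is a real function $H_t$ on the
cubes of this system with
\[
H_t(Q)=H_t(\widehat Q)+\beta^k\omega(z_Q,\beta^k).
\]
For $x\in X_0$ let $H_t(x)$ be the increasing limit of $H_t$ along the cubes that contain $x$.
By~\eqref{eq:harnack} this limit is finite, and
\begin{equation}\label{eq:height}
cI(x,\beta^k)\le H_t(x)-H_t(Q)\le CI(x,\beta^k)\qquad\text{if }x\in Q\in\mathcal D^t_k.
\end{equation}

Let $A$ be a $d$-bounded set with $x\in A\subset\{y\in X_0:\delta(x,y)<s\}$. We claim that $A$
lies in a cube $Q$ of some system $t$ such that
\begin{equation}\label{eq:claim}
0\le H_t(y)-H_t(Q)\le C_1s\qquad\text{for all }y\in A,
\end{equation}
where $C_1$ depends only on the data. If $A=\{x\}$, take a small cube. Otherwise let
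$R=\sup_{y\in A}d(x,y)$. Lemma~\ref{lem:metric}(a) gives $I(x,R)\le Cs$. For $y\in A$ we then
get from~\eqref{eq:harnack} that
\[
I(y,R)\le I(y,d(x,y))+C\int_{d(x,y)}^R\omega(x,r)\,dr\le Cs.
\]
Choose $Q\in\mathcal D^t_k$ with $B(x,2R)\subset Q$ and $\beta^k\le CR$. Now~\eqref{eq:height}
proves the claim.

Put $S=C_1s$. For each $t$ and each $i\in\Z$ consider the set
\[
\{y\in X_0:iS\le H_t(y)<(i+2)S\}.
\]
Call two of its points equivalent if they lie in a common cube $Q$ of the system $t$ with
$H_t(Q)\ge(i-1)S$. This is an equivalence relation, since intersecting cubes of one system are
nested. Let $\mathcal U_s$ consist of all the equivalence classes, for all $t$ and $i$.

Each point lies in at most $2K$ classes. If $x,y$ are equivalent through
$Q\in\mathcal D^t_k$, then $d(x,y)\le C\beta^k$, and~\eqref{eq:height} gives
$I(x,\beta^k)+I(y,\beta^k)\le CS$. Thus $\delta(x,y)\le Cs$. By~\eqref{eq:claim}, each set $A$
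as above lies in a single class, with $i=\lfloor H_t(Q)/S\rfloor$. Finally, the $\delta$-ball
about $x$ is an increasing union of such sets $A$. Only finitely many classes contain $x$, so one
of them contains the whole ball.
\end{proof}

\begin{prop}\label{prop:retract-p}
For each linear subspace $Y_0\subset\R^N$ there is $v=(v_1,\dots,v_N):X\to Y_0$ with
$v_j\in N^{1,p}(X)$ such that $|v-u|\le C\dist(u,Y_0)$ q.e.\ and
\[
\sum_j\|v_j\|_{N^{1,p}}^p\le C\sum_j\|u_j\|_{N^{1,p}}^p.
\]
\end{prop}

\begin{proof}
We first work in $(X_0,\delta)$, where $u$ and $D=\dist(u,Y_0)$ are $C$-Lipschitz. Fix $k\in\Z$.
For $U\in\mathcal U_{2^k}$ let $\theta_U=\min\{2^k,\dist_\delta(\cdot,X_0\setminus U)\}$. By
Lemma~\ref{lem:cover} we have $\sum_U\theta_U\ge2^k$, and the functions
$\psi_U=\theta_U/\sum_{U'}\theta_{U'}$ satisfy
\[
\sum_U|\psi_U(x)-\psi_U(y)|\le C2^{-k}\delta(x,y).
\]
Choose $x_U\in U$ and a point $a_U\in Y_0$ nearest to $u(x_U)$. Put $v^k=\sum_U\psi_Ua_U$. If
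$x\in U$ and $D(x)\le2^{k+1}$, then $|a_U-u(x)|\le C2^k$. Hence $|v^k-u|\le C2^k$ on
$\{D\le2^{k+1}\}$. Moreover, $v^k$ is $C$-Lipschitz on this set. For $\delta(x,y)\ge2^k$ this
follows from the last bound, and for $\delta(x,y)<2^k$ from
\[
v^k(x)-v^k(y)=\sum_U(\psi_U(x)-\psi_U(y))(a_U-u(x)).
\]

Take a partition of unity $(\zeta_k)_{k\in\Z}$ on $(0,\infty)$ such that $\zeta_k$ is
$C2^{-k}$-Lipschitz and vanishes outside $(2^{k-1},2^{k+1})$. Define
\[
v=u+\sum_k\zeta_k(D)(v^k-u)\quad\text{on }X_0,\qquad v=0\quad\text{on }X\setminus X_0.
\]
Then $v$ takes its values in $Y_0$, and $|v-u|\le CD\le C|u|$ on $X_0$. Each term of the sum is
$C$-Lipschitz on $X_0$, and at most two are non-zero at any point. So $v$ is $C$-Lipschitz for
$\delta$.

By Lemma~\ref{lem:metric}(b), the map $v$ is $d$-Lipschitz on each set $X_0\cap\{w\le t\}$, hence
measurable, and $Cw$ is a $p$-weak upper gradient of $v$. Thus $v_j\in N^{1,p}(X)$ and
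$\sum_j\|v_j\|_{L^p}^p\le C\sum_j\|u_j\|_{L^p}^p$.

It remains to sum the energies of the coordinates. Let $x\sim y$ be vertices of the graph of
Section~\ref{sec:net}. Choose a linear functional $\ell$ of norm one with
$\ell(v_{B_x}-v_{B_y})=|v_{B_x}-v_{B_y}|$. The Poincar\'e inequality for $\ell\circ v$ gives
\[
\sum_j|(v_j)_{B_x}-(v_j)_{B_y}|^p=|v_{B_x}-v_{B_y}|^p\le C\eps^p\fint_{4\lambda B_x}w^p\,d\mu.
\]
By~\eqref{eq:conv} and bounded overlap, the $p$-energies of the discrete convolutions of
$v_1,\dots,v_N$ have sum at most $C\int_Xw^p\,d\mu$. Let $\eps\to0$. Lower semicontinuity gives
$\sum_j\int_Xg_{v_j}^p\,d\mu\le C\int_Xw^p\,d\mu$, and~\eqref{eq:w} completes the proof.
\end{proof}

\begin{thm}\label{thm:p}
Let $1<p<\infty$, and let $X$ be complete and doubling and support a $p$-Poincar\'e inequality.
For every set $E\subset X$ there is a linear extension operator
$N^{1,p}(X)|_E\to N^{1,p}(X)$ whose norm is bounded in terms of the data alone.
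\end{thm}

\begin{proof}
We apply Lemma~\ref{lem:select} to the reflexive space $\mathcal X=N^{1,p}(X)$ with its weak
topology, and to the closed subspace $\mathcal N$ of functions that vanish q.e.\ on $E$. Given
$u_1,\dots,u_N$, not all zero, let
\[
Y_0=\Big\{a\in\R^N:\sum_ja_ju_j\in\mathcal N\Big\}^\perp,
\]
and take $v$ from Proposition~\ref{prop:retract-p}. If $\sum_ja_ju_j\in\mathcal N$, then
$\sum_ja_jv_j=0$. So $Tu_j=v_j$ defines a linear map on the span of the $u_j$ that vanishes on
its intersection with $\mathcal N$. Testing against a basis of $Y_0^\perp$ shows that
$u(x)\in Y_0$ for q.e.\ $x\in E$. Hence $v_j-u_j\in\mathcal N$, and $T$ is a selection with the
required bound.
\end{proof}

In particular, taking $E=\R^n\setminus\Omega$, we see that $W^{1,p}_0(\Omega)$ is complemented in
$W^{1,p}(\R^n)$ for every open set $\Omega$, by a projection of norm at most $C(n,p)$.

\begin{remark}
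The metric $\delta$ also describes the trace space. For $0\le g\in L^p(X)$ let $I_g$ be the
function $I$ formed with $N=1$ and $g_1=g$. A function $f$ on $E$ belongs to $N^{1,p}(X)|_E$ if
and only if, for some such $g$ and all $x,y\in E$ outside a set of capacity zero,
\[
|f(x)|\le I_g(x,1)\quad\text{and}\quad|f(x)-f(y)|\le I_g(x,d(x,y))+I_g(y,d(x,y)).
\]
The trace norm is comparable to the infimum of $\|g\|_{L^p}$.

Indeed, if $u$ extends $f$, then the telescoping sum in Lemma~\ref{lem:metric} shows that
$g=C(|u|+g_u)$ works. Conversely, given $g\ne0$, form $w$ and $\delta$ on
$\{I_g(\cdot,1)<\infty\}$. The function $b(x)=\inf_y(I_g(y,1)+\delta(x,y))$ is $1$-Lipschitz for
$\delta$, and $cI_g(\cdot,1)\le b\le w$ by~\eqref{eq:harnack}. Take the McShane extension of $f$
for $\delta$ and truncate it at $\pm Cb$. By Lemma~\ref{lem:metric}(b), this is an extension of
norm at most $C\|g\|_{L^p}$.
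\end{remark}

\section{Linear extension of BV functions under a $1$-Poincar\'e inequality}\label{sec:BV}

From now on $X$ supports a $1$-Poincar\'e inequality. The maximal estimate~\eqref{eq:w} is no
longer available, and we work instead with partitions of the graph $V$ of Section~\ref{sec:net}.
All constants are independent of $\eps$ and of the finite-dimensional normed space $Y$ in which
our maps take their values.

Give the edge $xy$ the weight $c_{xy}=(m_x+m_y)/\eps$. For disjoint $F,G\subset V$ let $c(F,G)$
be the total weight of the edges between $F$ and $G$. For $v:V\to Y$ put
\begin{gather*}
m(F)=\sum_{x\in F}m_x,\qquad P(F)=c(F,V\setminus F),\\
\nu_v(F)=\sum_{\text{edges }xy\subset F}c_{xy}|v(x)-v(y)|,\qquad
\|v\|_V=\sum_{x\in V}m_x|v(x)|+\nu_v(V).
\end{gather*}
Up to Proposition~\ref{prop:retract-1}, a \emph{ball} has its center in $V$ and radius
$r\ge\eps$, and it is identified with its set of vertices. It is \emph{dyadic} if $r$ is an
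integer power of $2$. We put $h(B)=m(B)/r$. Note that $m(B)$ is comparable to $\mu(B)$.

We will often choose a level $t$ by the coarea formula. This just says that the set of $t$ for
which an edge $xy$ leaves $\{\phi<t\}$ has length $|\phi(x)-\phi(y)|$.

\begin{lem}\label{lem:graph}
Let $B$ be a ball of radius $r$.
\begin{enumerate}[(a)]
\item For $v:V\to Y$ there is $a\in Y$ with $\sum_{x\in B}m_x|v(x)-a|\le Cr\,\nu_v(\lambda B)$.
\item If $F\subset B$ and $m(F)\le m(B)/2$, then $P(F)\ge c\,(m(F)/m(B))^\kappa h(B)$.
\item For $W\subset V$ there is a ball $B'$ with $B\subset B'\subset2B$ and
$c(W\cap B',V\setminus B')\le Cm(W\cap2B)/r$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\bar v=v(x)$ on $\frac14B_x$. For $x\in B$ these sets are disjoint and lie in the ball
$2B$ of $X$. So (a) follows from~\eqref{eq:vectorPI} and~\eqref{eq:conv}. In the same way (b)
follows from~\eqref{eq:SP} with $v=\chi_F$. For (c), average over the radius of $B'$ in
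$[r,2r]$. An edge at $x$ has weight at most $Cm_x/\eps$, and it leaves $B'$ for a proportion at
most $3\eps/r$ of the radii.
\end{proof}

We first construct partitions under an upper bound on the density of the energy.

\begin{lem}\label{lem:light}
Let $K\ge1$, let $R\ge\eps$ be a power of $2$, and let $v:V\to Y$ satisfy $|v|\le1$. Assume that
$\nu_v(B)\le Kh(B)$ for all dyadic balls of radius less than $R$. Then each finite $W\subset V$
has a partition $\mathcal F$ such that $\diam v(F)\le1/2$ for $F\in\mathcal F$ and
\[
\sum_{F\in\mathcal F}P(F)\le C_K\big(P(W)+\nu_v(W)+m(W)/R\big).
\]
Here $C_K$ depends only on $K$ and the data.
\end{lem}

\begin{proof}
Each dyadic ball $B$ of radius $r\le R$ satisfies
\begin{equation}\label{eq:light}
\nu_v(4\lambda B)\le C_Kh(B).
\end{equation}
If $r\le16\eps$, this follows from $|v|\le1$. Otherwise we cover the edges in $4\lambda B$ by
boundedly many balls of radius $r/2$.

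Let $0<\eta<1/2$ be a constant, depending only on the data, to be fixed below. We describe how to
remove a non-empty set $F$ from a non-empty finite set $W$. Choose a dyadic ball $B$ of the
largest possible radius $r\le R$ such that $m(W\cap B)\ge\eta\,m(B)$. Such balls exist, because a
ball of radius $\eps$ is a single vertex.

We claim that there is a set $L\subset Y$ with at most $C_K$ points such that the function
$\phi=16\dist(v,L)$ satisfies
\begin{equation}\label{eq:popular}
m(W\cap B\cap\{\phi<1\})\ge\tfrac\eta2\,m(B).
\end{equation}
Let $0<\tau<1$. If $\tau r<\eps$, take $L=v(B)$. Otherwise cover $B$ by balls of radius $\tau r$
with $\tau r$-separated centers in $B$, and let $L$ consist of the points $a$ that
Lemma~\ref{lem:graph}(a) gives for these balls. By bounded overlap and~\eqref{eq:light},
\[
\sum_{x\in B}m_x\phi(x)\le C\tau r\,\nu_v(2\lambda B)\le C_K\tau\,m(B).
\]
The claim follows once $\tau$ is small in terms of $K$, $\eta$ and the data.

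Let $G=W\cap2B\cap\{\phi<2\}$, and let $e=\nu_v(W)-\nu_v(W\setminus G)$ be the energy of the
edges in $W$ that meet $G$. In both cases below we take
\[
F=W\cap B'\cap\{\phi<t\}
\]
for a suitable ball $B'$ and level $t$.

\emph{Case 1: $r=R$ or $e\ge\eta h(B)$.} By Lemma~\ref{lem:graph}(c), the coarea formula
and~\eqref{eq:light}, we can choose $2B\subset B'\subset4B$ and $2<t<3$ so that
$c(F,W\setminus F)\le C_1h(B)$, where $C_1$ depends only on $K$ and the data. Hence
\[
P(W\setminus F)\le P(W)+C_1h(B).
\]
Since $F\supset G$, removing $F$ lowers $\nu_v(W)+m(W)/R$ by at least $\frac\eta2h(B)$. When
$r=R$ this follows from~\eqref{eq:popular}.

\emph{Case 2: $r<R$ and $e<\eta h(B)$.} By the maximality of $r$ we have
$m(W\cap2B)<\eta\,m(2B)$. By Lemma~\ref{lem:graph}(c) and the coarea formula, we can choose
$B\subset B'\subset2B$ and $1<t<2$ so that
\[
c(F,W\setminus F)\le Cm(W\cap2B)/r+16e\le C\eta\,h(B).
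\]
By~\eqref{eq:popular} and Lemma~\ref{lem:graph}(b), applied in $2B$, we have
$P(F)\ge c\,\eta^\kappa h(B)$. These constants $c,C$ do not depend on $K$ or $\eta$. As
$\kappa<1$, we can fix $\eta$ so small that
\[
P(W\setminus F)=P(W)-P(F)+2c(F,W\setminus F)\le P(W)-\eta h(B).
\]

In both cases $F\ne\emptyset$, and its removal lowers the quantity
\[
\Phi(W)=P(W)+\frac{2(C_1+1)}{\eta}\big(\nu_v(W)+m(W)/R\big)
\]
by at least $\eta h(B)$.

Next we subdivide $F$. For each $a\in L$ choose $3<t_a<4$ so that the edges in $4B$ that leave
$\{16|v-a|<t_a\}$ have total weight at most $16\nu_v(4B)$. These sets cover $F$. Order them, and
assign each vertex of $F$ to the first set that contains it. On each resulting piece the image of
$v$ has diameter at most $1/2$. The edges of $W$ that were cut in removing and subdividing $F$
have total weight at most
\[
C_Kh(B)\le C_K\eta^{-1}\big(\Phi(W)-\Phi(W\setminus F)\big).
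\]

Repeat this step with $W\setminus F$ until no vertex is left. The total weight of the cut edges
is at most $C_K\eta^{-1}\Phi(W)$. The sum of the perimeters of the pieces equals $P(W)$ plus
twice this weight.
\end{proof}

The density bound can be removed, because a ball of large density pays for cutting itself out.

\begin{prop}\label{prop:partition}
Let $W\subset V$ be finite and $u:W\to Y$. Then $W$ has a partition $\mathcal F$ such that
$\diam u(F)\le1/2$ for $F\in\mathcal F$ and
\[
\sum_{F\in\mathcal F}P(F)\le C\,\Psi(W),\qquad\text{where }\Psi(W)=P(W)+\nu_u(W)+m(W).
\]
\end{prop}

\begin{proof}
Replace $u$ by the map $x\mapsto(\min\{1,|u(x)-u(z)|\})_{z\in W}$ into $\ell^\infty(W)$. This
truncates all distances between values at $1$, so we may assume that $|u|\le1$. Let $C_0\ge1$ be
such that the bound in Lemma~\ref{lem:graph}(c) is always at most $C_0h(B)$. Put $K=4C_0$.

We use induction on the cardinality of $W$. Let $v=u$ on $W$ and $v=0$ elsewhere. Call a dyadic
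ball of radius at most $1$ \emph{heavy} if $\nu_v(B)>Kh(B)$. If no ball is heavy, apply
Lemma~\ref{lem:light} with $R=1$.

Otherwise let $B$ be a heavy ball of the smallest radius $R$. Take $B'$ from
Lemma~\ref{lem:graph}(c), and put $W_1=W\cap B'$ and $W_2=W\setminus B'$. An edge that
contributes to $\nu_v(B)$ either lies in $W_1$ or joins $W_1$ to $V\setminus W$. Thus
$\Psi(W_1)\ge\nu_v(B)>Kh(B)$, and in particular $W_1\ne\emptyset$. Also
$\Psi(W_1)+\Psi(W_2)\le\Psi(W)+2C_0h(B)$. It follows that
\[
\tfrac12\Psi(W_1)+\Psi(W_2)\le\Psi(W).
\]
By the minimality of $R$, Lemma~\ref{lem:light} applies to $v$. It gives a partition of $W_1$ of
total perimeter at most
\[
C_K\big(\Psi(W_1)+m(2B)/R\big)\le C_2\Psi(W_1),
\]
where $C_2\ge C_K$ depends only on the data. Applying the inductive hypothesis to $W_2$ proves
the claim with $C=2C_2$.
\end{proof}

We can now prove the counterpart of Proposition~\ref{prop:retract-p}.

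\begin{prop}\label{prop:retract-1}
Let $Y_0\subset Y$ be a linear subspace, and let $u:V\to Y$ satisfy $\|u\|_V<\infty$. There is
$v:V\to Y_0$ with $|v-u|\le5\dist(u,Y_0)$ and $\|v\|_V\le C\|u\|_V$.
\end{prop}

\begin{proof}
Assume first that $u$ has finite support, and let $D=\dist(u,Y_0)\le|u|$. By the coarea formula
there are $t_k\in(2^k,2^{k+1})$, $k\in\Z$, with
\[
\sum_k2^kP(\{D>t_k\})\le\nu_u(V).
\]
Let $\mathcal F_k$ be the partition of $W_k=\{t_k<D\le t_{k+1}\}$ that
Proposition~\ref{prop:partition} gives for $2^{-k}u$. In each $F\in\mathcal F_k$ choose a vertex
$x_F$, and let $v$ be equal on $F$ to a point of $Y_0$ nearest to $u(x_F)$. On $\{D=0\}$ let
$v=u$. Then $|v-u|\le5\cdot2^k\le5D$ on $W_k$. Edges inside a piece carry no energy of $v$. The
triangle inequality on the other edges gives
\begin{align*}
\nu_v(V)&\le\nu_u(V)+5\sum_k2^k\sum_{F\in\mathcal F_k}P(F)\\
&\le\nu_u(V)+C\sum_k\big(2^kP(W_k)+\nu_u(W_k)+2^km(W_k)\big)\le C\|u\|_V.
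\end{align*}
As $|v|\le6|u|$, this proves the claim.

In general, fix $o\in X$ and put
\begin{equation}\label{eq:cutoff}
\xi_i=(1-\dist(\cdot,B(o,i)))_+.
\end{equation}
Then $\xi_iu$ has finite support and $\|\xi_iu\|_V\le C\|u\|_V$. The corresponding maps $v$ are
pointwise bounded, so a subsequence converges pointwise. By Fatou's lemma the limit has the
required properties.
\end{proof}

Let $E\subset X$ be measurable. For $x\in V$ put $a_x=\mu(E\cap3B_x)/\eps$, and let
$V_E=\{x\in V:a_x>0\}$. For $f\in L^1(E)$ and $x\in V_E$ let $f_x$ be the mean of $f$ over
$E\cap3B_x$.

\begin{prop}\label{prop:approx}
There is a linear map $L_\eps:\BV(X)|_E\to\R^V$ such that, if $u\in\BV(X)$ and $f=u|_E$, then
\[
\|L_\eps f\|_V+\sum_{x\in V_E}a_x|L_\eps f(x)-f_x|\le C\|u\|_{\BV}.
\]
\end{prop}

\begin{proof}
Let $\mathcal X$ be the space of pairs $(v,b)\in\R^V\times\R^{V_E}$ with finite norm
\[
\|v\|_V+\sum_{x\in V_E}a_x|v(x)-b(x)|,
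\]
and let $\mathcal N=\{(v,b)\in\mathcal X:b=0\}$. In the topology of pointwise convergence
$\mathcal N$ is closed and closed balls are compact.

Regard $N$ pairs $(v_j,b_j)$ as one pair of maps $v,b$ into $Y=\ell^1_N$, and let $Y_0$ be the
span of $b(V_E)$. Proposition~\ref{prop:retract-1} gives $v':V\to Y_0$ with
$\|v'\|_V\le C\|v\|_V$ and with $|v'-b|\le6|v-b|$ on $V_E$. Every linear relation among the $b_j$
also holds among the $v_j'$. So $(v_j,b_j)\mapsto(v_j',b_j)$ is a selection, and it satisfies the
hypothesis of Lemma~\ref{lem:select} with $p=1$. Hence there is a selection $T$ on $\mathcal X$
of norm at most $C$.

Given $u$ and $f$, put $v(x)=u_{B_x}$ and $b(x)=f_x$. Then
\[
a_x|v(x)-b(x)|\le\frac1\eps\int_{3B_x}|u-u_{B_x}|\,d\mu.
\]
By~\eqref{eq:BVPI} and bounded overlap, $(v,b)$ has norm at most $C\|u\|_{\BV}$. We have
$T(v,b)=(v',b)$, where $v'$ depends only on $b$, and does so linearly. Put $L_\eps f=v'$.
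\end{proof}

\begin{thm}\label{thm:BV}
Let $X$ be complete and doubling and support a $1$-Poincar\'e inequality. For every measurable
set $E\subset X$ there is a linear extension operator $\BV(X)|_E\to\BV(X)$ whose norm is bounded
in terms of the data alone.
\end{thm}

\begin{proof}
Let $f=u|_E$. By Proposition~\ref{prop:approx} and~\eqref{eq:conv}, we have
$\|\overline{L_\eps f}\|_{\BV}\le C\|u\|_{\BV}$. Using also~\eqref{eq:BVPI}, we get
\[
\int_E|\overline{L_\eps f}-f|\,d\mu
\le\sum_{x\in V_E}\Big(\eps a_x|L_\eps f(x)-f_x|+2\int_{3B_x}|u-u_{3B_x}|\,d\mu\Big)
\le C\eps\|u\|_{\BV}.
\]
Take the limit of $\overline{L_{2^{-n}}f}$ in $L^1_{\rm loc}(X)$ along a fixed non-principal
ultrafilter on the positive integers. It exists by compactness and is linear in $f$. It equals
$f$ a.e.\ on $E$, and its norm is at most $C\|u\|_{\BV}$.
\end{proof}

In particular, every BV-extension domain in $X$ has a bounded linear extension operator.

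\section{Linear extension from $N^{1,1}$-extension domains}

The limit in the last proof may have jumps even when $f$ is the restriction of a Sobolev
function. To stay in $N^{1,1}(X)$, we will split $f$ into an absolutely convergent series and use
a different value of $\eps$ for each term.

In this section $\Omega\ne X$ is a domain such that each function in $N^{1,1}(\Omega)$ is the
restriction of a function in $N^{1,1}(X)$. We write $\|f\|$ for the norm in $N^{1,1}(\Omega)$. By
the open mapping theorem there is $\Lambda$ such that each $f$ has an extension of norm at most
$\Lambda\|f\|$. Constants may now depend on $\Lambda$ as well. The first lemma is due to
Haj\l asz, Koskela and Tuominen~\cite{HKT} when $X=\R^n$.

\begin{lem}\label{lem:density}
If $x\in\Omega$ and $0<r\le\min\{1,\frac12\diam\Omega\}$, then
$\mu(\Omega\cap B(x,r))\ge c\,\mu(B(x,r))$.
\end{lem}

\begin{proof}
Put $B=B(x,r)$. As $\Omega$ is connected, there is $x'\in\Omega$ with $d(x,x')=r/2$. The balls
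$B(x,r/4)$ and $B(x',r/4)$ are disjoint. Let $B(z,r/4)$ be one of them whose intersection with
$\Omega$ has the least measure. For $i\ge0$ put $r_i=(1+2^{-i})r/8$ and
$b_i=\mu(\Omega\cap B(z,r_i))/\mu(B)$.

There is a cutoff function that equals $1$ on $B(z,r_{i+1})$, vanishes outside $B(z,r_i)$, and
has norm at most $C2^ib_i\mu(B)/r$ in $N^{1,1}(\Omega)$. Any extension of it from $\Omega$ takes
each of the values $0$ and $1$ on a subset of $B$ of measure at least $b_{i+1}\mu(B)$.
So~\eqref{eq:SP} gives $b_{i+1}^\kappa\le C2^ib_i$. By iteration,
\[
b_0\ge b_k^{\kappa^k}\prod_{i<k}(C2^i)^{-\kappa^i}.
\]
Since $\inf_kb_k>0$, letting $k\to\infty$ gives $b_0\ge c$.
\end{proof}

Let $\rho=\min\{1,\dist(\cdot,X\setminus\Omega)\}$. Take a Whitney cover of $\Omega$ by balls
$U_i=B(x_i,r_i)$, with $r_i=\rho(x_i)/(100\lambda)$, such that the balls $10\lambda U_i$ have
bounded overlap. Take also a partition of unity on $\Omega$ by $C/r_i$-Lipschitz functions
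$\psi_i$ supported in $2U_i$. Let $Z$ be the space of real sequences with finite norm
\[
\|z\|_Z=\sum_i\mu(U_i)|z_i|+\sum_{i,j:\,2U_i\cap2U_j\ne\emptyset}\frac{\mu(U_i)}{r_i}|z_i-z_j|.
\]
By listing the terms of these sums without the absolute values, we regard $Z$ as a subspace of
$\ell^1$. Let $\Pi_n$ be the projection of $\ell^1$ onto the first $n$ coordinates. Define
\[
Jf=(f_{U_i})_i,\qquad \Sigma z=\sum_iz_i\psi_i,\qquad S=\Sigma J.
\]
The map $J:N^{1,1}(\Omega)\to Z$ is bounded by the Poincar\'e inequality. The map
$\Sigma:Z\to N^{1,1}(\Omega)$ is bounded as in~\eqref{eq:conv}.

\begin{lem}\label{lem:zero}
Let $T_*f=f-Sf$ in $\Omega$ and $T_*f=0$ outside $\Omega$. Then $T_*$ is a bounded linear map
from $N^{1,1}(\Omega)$ to $N^{1,1}(X)$.
\end{lem}

\begin{proof}
Put $F=f-Sf$. The Poincar\'e inequality on the balls $2U_i$ gives
$\int_\Omega|F|/\rho\,d\mu\le C\|f\|$. Let $\zeta_k=\min\{1,(k\rho-1)_+\}$. The functions
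$\zeta_kF$, extended by zero, have norm at most $C\|f\|$ in $N^{1,1}(X)$. For $l>k$,
\[
\|(\zeta_l-\zeta_k)F\|_{N^{1,1}(X)}\le
C\int_{\Omega\cap\{\rho\le2/k\}}\big(g_F+|F|/\rho\big)\,d\mu.
\]
So they form a Cauchy sequence, and their pointwise limit is $T_*f$.
\end{proof}

\begin{lem}\label{lem:Tn}
For large $n$ there are linear maps $T_n:N^{1,1}(\Omega)\to N^{1,1}(X)$ of norm at most $C$ such
that the restrictions $A_nf=(T_nf)|_\Omega$ satisfy the following.
\begin{enumerate}[(a)]
\item $A_nf$ depends only on the means of $f$ over finitely many bounded subsets of $\Omega$.
\item $\|J(A_nf-f)\|_Z\to0$ for each $f\in N^{1,1}(\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\eps=2^{-n}$ and $E=\Omega$, and let $V'$ be the set of $x\in V$ for which $2B_x$ meets
$\Omega$. For large $n$, Lemma~\ref{lem:density} gives $a_x\ge c\,m_x/\eps$ on $V'$. Put
$v(x)=f_x$ on $V'$ and $v=L_\eps f$ elsewhere. By Proposition~\ref{prop:approx},
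\[
\|v\|_V\le\|L_\eps f\|_V+C\sum_{x\in V'}a_x|L_\eps f(x)-f_x|\le C\|f\|.
\]
Define $T_nf=\xi_n\bar v$, with $\xi_n$ as in~\eqref{eq:cutoff}. These maps are uniformly
bounded. On $\Omega$ we have $A_nf=\sum_{x\in V'}f_x\,\xi_n\varphi_x$, which is a finite sum.
This proves (a).

Let $u\in N^{1,1}(X)$ extend $f$. If $z\in\Omega\cap2B_x$, then Lemma~\ref{lem:density} and the
Poincar\'e inequality give
\[
|f_x-u_{B(z,5\eps)}|\le C\eps\fint_{B(z,5\lambda\eps)}g_u\,d\mu.
\]
It follows that $A_nf\to f$ in $L^1(\Omega)$, so $JA_nf\to Jf$ in each coordinate. It also
follows that, for a.e.\ $z\in\Omega$,
\[
|A_nf(z)|+g_{A_nf}(z)\le G_n(z):=C\fint_{B(z,5\lambda\eps)}(|u|+g_u)\,d\mu.
\]
The sequence $(G_n)$ converges in $L^1(X)$.

Let $\Omega_k$ be the union of the balls $10\lambda U_i$ over the indices $i$ that occur in the
coordinates after the $k$-th. These sets decrease to the empty set. By the Poincar\'e inequality,
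\[
\sup_n\|JA_nf-\Pi_kJA_nf\|_{\ell^1}\le C\sup_n\int_{\Omega_k}G_n\,d\mu\to0
\qquad\text{as }k\to\infty.
\]
Together with the convergence of each coordinate, this proves (b).
\end{proof}

\begin{lem}\label{lem:blocks}
There are bounded finite rank operators $R_k$, $k\ge1$, on $N^{1,1}(\Omega)$ such that
$\sum_k\|R_kf\|\le C\|f\|$ and $\sum_kR_kf=S^2f$ for all $f$.
\end{lem}

\begin{proof}
The closed unit ball $K$ of $Z$ is compact and metrizable in the topology of coordinatewise
convergence. On $K$ consider the functions
\[
F_n(z)=\|JA_n\Sigma z-\Pi_nJ\Sigma z\|_{\ell^1}.
\]
They are uniformly bounded, and they tend to $0$ pointwise by Lemma~\ref{lem:Tn}(b).

They are also continuous. Indeed, if $z^l\to z$ in $K$, then $\Sigma z^l\to\Sigma z$ pointwise.
By the extension property and~\eqref{eq:SP}, these functions are bounded in
$L^{1/\kappa}(\Omega\cap B)$ for each ball $B$. So they converge in $L^1(\Omega\cap B)$. Both
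terms in $F_n(z)$ depend linearly on finitely many means of $\Sigma z$ over bounded sets, and
continuity follows.

By dominated convergence, $F_n\to0$ weakly in $C(K)$. Mazur's lemma gives finite convex
combinations with $\sum_n\alpha^k_nF_n\le2^{-k}$ on $K$. We may arrange that all indices used at
step $k+1$ exceed those used at step $k$. Put
\[
A_k'=\sum_n\alpha_n^kA_n,\qquad\Pi_k'=\sum_n\alpha^k_n\Pi_n,\qquad A_0'=0,\quad\Pi_0'=0.
\]
The operator $\Pi_k'$ multiplies each coordinate by a number that increases to $1$ with $k$.
Hence $\sum_k\|(\Pi'_k-\Pi'_{k-1})y\|_{\ell^1}=\|y\|_{\ell^1}$ for $y\in\ell^1$. Also
\[
\|JA_k'\Sigma z-\Pi'_kJ\Sigma z\|_{\ell^1}\le2^{-k}\|z\|_Z.
\]
Therefore
\[
\sum_k\|J(A_k'-A_{k-1}')\Sigma z\|_Z\le\|J\Sigma z\|_Z+2\|z\|_Z.
\]
Taking $z=Jf$ shows that $R_k=S(A'_k-A'_{k-1})S$ satisfies the required bound. The partial sums
$SA_k'Sf$ converge to $S^2f$ by Lemma~\ref{lem:Tn}(b).
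\end{proof}

\begin{thm}\label{thm:one}
Let $X$ be complete and doubling and support a $1$-Poincar\'e inequality. For a domain
$\Omega\subset X$ the following are equivalent:
\begin{enumerate}
\item Each function in $N^{1,1}(\Omega)$ is the restriction of a function in $N^{1,1}(X)$.
\item There is a bounded linear extension operator $N^{1,1}(\Omega)\to N^{1,1}(X)$.
\end{enumerate}
In particular, every $W^{1,1}$-extension domain in $\R^n$ has a bounded linear extension
operator.
\end{thm}

\begin{proof}
We only need to derive the second statement from the first, and we may assume that
$\Omega\ne X$. The operators
\[
\widetilde T_nf=T_nf+T_*(f-A_nf)
\]
are uniformly bounded, and $f-(\widetilde T_nf)|_\Omega=S(f-A_nf)$ tends to zero for each $f$ by
Lemma~\ref{lem:Tn}(b). As $R_k$ has finite rank, there is $n_k$ such that
\[
\|R_kf-(\widetilde T_{n_k}R_kf)|_\Omega\|\le2^{-k-1}\|f\|\qquad\text{for all }f.
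\]
Define
\[
Tf=T_*(f+Sf)+\sum_{k\ge1}\widetilde T_{n_k}R_kf.
\]
By Lemmas~\ref{lem:zero} and~\ref{lem:blocks}, the series converges absolutely in $N^{1,1}(X)$
and $T$ is bounded. On $\Omega$ the first term equals $f-S^2f=f-\sum_kR_kf$. Hence
$\|f-(Tf)|_\Omega\|\le\frac12\|f\|$, and so the operator $\Theta f=(Tf)|_\Omega$ is invertible on
$N^{1,1}(\Omega)$. The required extension operator is $T\Theta^{-1}$.
\end{proof}

\end{document}
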